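\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[centertags]{amsmath}
\usepackage{amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{notation}{Notation}

\newcommand{\nn}{\mathbb{N}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\ee}{\varepsilon}
\newcommand{\meg}{\geqslant}
\newcommand{\mik}{\leqslant}
\newcommand{\con}{\smallfrown}
\newcommand{\mm}{\mathcal{M}}
\newcommand{\ww}{\mathcal{W}}
\newcommand{\dom}{\operatorname{dom}}

\begin{document}

\title[Independent sets of positive density]{Uncountably Chromatic Graphs with Independent Sets of Positive Density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Erd\H{o}s, Hajnal and Szemer\'edi asked whether there are a real $\delta>0$ and a graph of size and chromatic number $\aleph_1$ in which any $n$ vertices include an independent set of size at least $\delta n$. We show that this question is independent of ZFC. The answer is negative under the Proper Forcing Axiom, and also in a model obtained without large cardinals. There, every uncountably chromatic graph of size $\aleph_1$ contains all blow-ups of finite graphs of arbitrarily large fractional chromatic number. In the other direction, we give a ZFC example of size continuum with $\delta=1/4$, so the answer is positive under the Continuum Hypothesis.
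\end{abstract}
\maketitle

\section{Introduction}

A graph may have uncountable chromatic number even though all of its finite subgraphs have very large independent sets. For an infinite graph $G$, let $i_G(n)$ be the largest integer $m$ such that any $n$ vertices of $G$ include $m$ independent ones. Borrowing a term that Fremlin introduced for hereditary families of finite sets (see \cite{F}, \cite{DK}), we call $G$ \emph{$\delta$-filling} if $i_G(n)\meg\delta n$ for all $n$. The standard example is the shift graph on a cardinal $\kappa$ (see \cite{EH}), in which $(\alpha,\beta)$ is joined to $(\beta,\gamma)$ whenever $\alpha<\beta<\gamma<\kappa$. It is $1/4$-filling, and it is uncountably chromatic precisely when $\kappa>2^{\aleph_0}$. Erd\H{o}s, Hajnal and Szemer\'edi \cite{EHS} attained every $\delta<1/2$ on still larger sets of vertices. They also showed that the Specker graph, the usual example on $\aleph_1$ vertices, is not $\delta$-filling for any $\delta>0$. They then asked whether some graph with $\aleph_1$ vertices and chromatic number $\aleph_1$ is $\delta$-filling for some $\delta>0$. This is the second part of Problem 75 in \cite{Bl}.

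The closest positive results known to us are those of Komj\'ath and Shelah \cite{KS} and Lambie-Hanson \cite{LH} on slowly growing chromatic numbers of finite subgraphs. They imply that consistently, for every function $g$ tending to infinity, there is a graph of size and chromatic number $\aleph_1$ with $i_G(n)\meg n/g(n)$ for all large $n$. That approach cannot give a bounded $g$, since the chromatic numbers of the finite subgraphs have to be unbounded. On the negative side, Hajnal and M\'at\'e \cite{HM} used Martin's Axiom to color the graphs on $\omega_1$ that are generated by ladder systems. We know of no earlier result deciding the question under an additional axiom.

Here we show that the question cannot be decided in ZFC. Let $\nn=\{0,1,\ldots\}$ and let $\chi_f$ denote the fractional chromatic number. A finite graph $F$ on $\{0,\ldots,k-1\}$ will be called a \emph{pattern} of $G$ if $G$ contains all of its blow-ups. This means that for all positive integers $m_0,\ldots,m_{k-1}$ there are pairwise disjoint sets of vertices $I_0,\ldots,I_{k-1}$, with $|I_i|=m_i$, such that every pair in $I_i\times I_j$ is an edge of $G$ whenever $i$ and $j$ are adjacent in $F$. Our main result is the following.

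\begin{thm}\label{main}
The following statement is a consequence of the Proper Forcing Axiom (PFA), and it is consistent relative to ZFC alone. If $G$ is a graph with $\aleph_1$ vertices and uncountable chromatic number, then
\begin{enumerate}
\item[(i)] for every $0<\delta\mik1$ there is a pattern $F$ of $G$ with $\chi_f(F)>1/\delta$, and
\item[(ii)] $\lim_n i_G(n)/n=0$.
\end{enumerate}
\end{thm}

It is complemented by a construction in ZFC, which for $\kappa=\aleph_0$ has fewer vertices than any uncountably chromatic shift graph.

\begin{thm}\label{example}
For every infinite cardinal $\kappa$ there is a triangle-free $1/4$-filling graph with $2^\kappa$ vertices and chromatic number $\kappa^+$.
\end{thm}

\begin{cor}\label{independence}
The question of Erd\H{o}s, Hajnal and Szemer\'edi has a positive answer under the Continuum Hypothesis (CH) and a negative answer under PFA. If ZFC is consistent, then it does not decide the question.
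\end{cor}

Parts of the proof resemble that of the density theorem of Todorcevic and Tyros \cite{TT} for products of finite sets. They turn a density hypothesis into a family of events and apply a correlation inequality to these events. A Fubini argument then selects a homogeneous product one level at a time, and the finite products are finally assembled into an infinite one. In our setting the density hypothesis is applied to the products $I_i\times I_j$, and a correlation inequality appears in a partition form (Lemma \ref{correlation}). A selection by levels appears in Lemma \ref{selection}. The last step differs: in \cite{TT} it is a computation of ordinal ranks, whereas we assemble the finite approximations by forcing. For this we use Todorcevic's method of models as side conditions \cite{To}, with the symmetric systems of Asper\'o and Mota \cite{AM}.

The forcing is guided by an auxiliary graph $G^*$, whose vertices are ultrafilters. We begin with its construction.

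\section{The definition of the graph $G^*$}

We write $G(v)$ for the set of neighbors of a vertex $v$ of $G$. Let $F$ be a graph on $\{0,\ldots,k-1\}$ and let $0<\delta\mik1$. By linear programming duality (see \cite{SU}), the inequality $\chi_f(F)\mik1/\delta$ is equivalent to each of the following.
\begin{enumerate}
\item[(F1)] Some random independent subset of $F$ contains each vertex with probability at least $\delta$.
\item[(F2)] For all positive integers $m_0,\ldots,m_{k-1}$ there is an independent subset $S$ of $F$ with $\sum_{i\in S}m_i\meg\delta\sum_{i<k}m_i$.
\end{enumerate}

By \cite[Lemma 2]{TT}, any sufficiently long list of events of measure at least $\ee$ contains two that meet in measure almost $\ee^2$. We need to split a whole family of events into countably many classes of such pairs. That the intersections can be made positive is the $\sigma$-linkedness theorem of Dow and Stepr\=ans \cite{DS}. We give a direct argument.

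\begin{lem}\label{correlation}
Let $0<\theta<\ee\mik1$ and $|X|\mik2^{\aleph_0}$. Let $(A_x)_{x\in X}$ be events in a probability space with $\mu(A_x)\meg\ee$ for all $x\in X$. Then there is $c:X\to\nn$ such that $\mu(A_x\cap A_y)\meg\theta^2$ whenever $c(x)=c(y)$.
\end{lem}
\begin{proof}
In the real space $L_2(\mu)$ put $f_x=\mathbf{1}_{A_x}-\mu(A_x)$. Then $\|f_x\|\mik1$ and
\[\mu(A_x\cap A_y)=\mu(A_x)\mu(A_y)+\langle f_x,f_y\rangle.\]
The closed span of these vectors has an orthonormal basis $(e_b)_{b\in B}$ with $B\subseteq2^{\nn}$. Let $\eta=(\ee^2-\theta^2)/3$. For each $x$ choose a finite rational combination $g_x=\sum_{b\in S_x}a_{x,b}e_b$ with $\|f_x-g_x\|\mik\eta$. Choose also $n_x\in\nn$ such that the sequences $b\upharpoonright n_x$, for $b\in S_x$, are distinct. Give $x$ the color
\[\big(n_x,\{(b\upharpoonright n_x,a_{x,b}):b\in S_x\}\big).\]
There are only countably many colors. If $x$ and $y$ have the same color, then $a_{x,b}=a_{y,b}$ for every $b\in S_x\cap S_y$, so $\langle g_x,g_y\rangle\meg0$. Therefore
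\[\langle f_x,f_y\rangle\meg-\eta-(1+\eta)\eta\meg-3\eta,\]
and $\mu(A_x\cap A_y)\meg\ee^2-3\eta=\theta^2$.
\end{proof}

\begin{cor}\label{fractional}
Let $0<\delta\mik1$. If a graph has at most $2^{\aleph_0}$ vertices and $\chi_f(F)\mik1/\delta$ for each of its finite subgraphs $F$, then it is countably chromatic.
\end{cor}
\begin{proof}
Let $X$ be the set of vertices and $K\subseteq\{0,1\}^X$ the compact space of independent sets. The sets $A_x=\{S\in K:x\in S\}$ are clopen. For finite $Y\subseteq X$, the Radon probability measures on $K$ with $\mu(A_x)\meg\delta$ for all $x\in Y$ form a weak$^*$ closed set, which is nonempty by (F1). By compactness, one measure works for all $x\in X$. Adjacent vertices give disjoint events, so Lemma \ref{correlation} with $\ee=\delta$ and $\theta=\delta/2$ yields a proper coloring.
\end{proof}

From here to the end of Subsection \ref{sub_selection} we assume CH. We fix a real $0<\delta\mik1$ and a graph $G$ on $\omega_1$ such that
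\begin{equation}\label{hyp}
\chi_f(F)\mik1/\delta\quad\text{for every pattern $F$ of $G$.}
\end{equation}

\begin{notation}
Let $\alpha$ be a countably infinite ordinal, let $r\in\nn$, and let $W$ be an ultrafilter on $\alpha^r$. We call $r$ the \emph{dimension} of $W$. For $A\subseteq\omega_1^r$ we write $A\in W$ when $A\cap\alpha^r\in W$. For $a<r$, the image of $W$ under the $a$th coordinate map is an ultrafilter on $\alpha$, denoted by $W^a$. The set $\alpha^0$ has one element, and we regard its only ultrafilter as belonging to every $\alpha$.
\end{notation}

\begin{lem}\label{family}
There is a family $\ww$ of at most $\aleph_1$ ultrafilters as above which contains the ultrafilter of dimension $0$ and has the following property. Let $W\in\ww$ be an ultrafilter on $\alpha^r$ and let $\mathcal{A}$ be a countable family of subsets of $\alpha^{r+1}$. If $\mathcal{A}\cup\{B\times\alpha:B\in W\}$ has the finite intersection property, then it is included in a member of $\ww$ which is an ultrafilter on $\alpha^{r+1}$.
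\end{lem}
\begin{proof}
Proceed by induction on the dimension, choosing one ultrafilter for each relevant triple $(\alpha,W,\mathcal{A})$. By CH there are at most $\aleph_1$ triples at each step.
\end{proof}

\begin{defn}
Let $X$ be the set of all nonprincipal ultrafilters of the form $W^a$ with $W\in\ww$. For $U\in X$, let $\alpha_U$ be the ordinal on which $U$ is an ultrafilter, and put
\[Z_U=\{v\in\omega_1:G(v)\in U\}.\]
The graph $G^*$ has vertex set $X$. Its edges are the pairs $\{U,V\}$ such that $\alpha_U<\alpha_V$ and $Z_U\in V$.
\end{defn}

\begin{lem}\label{patterns}
Every finite subgraph of $G^*$ is a pattern of $G$.
\end{lem}
\begin{proof}
List the vertices of the subgraph as $V_0,\ldots,V_{k-1}$ so that the ordinals $\alpha_{V_i}$ are nondecreasing, and write $i\sim j$ if $V_i$ and $V_j$ are adjacent. Given $m_0,\ldots,m_{k-1}$, we choose $I_{k-1},\ldots,I_0$, in this order, such that
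\begin{enumerate}
\item[(a)] $I_j\subseteq Z_{V_i}$ whenever $i<j$ and $i\sim j$, and
\item[(b)] $I_j\subseteq G(v)$ whenever $j<l$, $j\sim l$ and $v\in I_l$.
\end{enumerate}
Suppose that $I_l$ has been chosen for all $l>j$. Each set $Z_{V_i}$ in (a) belongs to $V_j$ by the definition of $G^*$. Each set $G(v)$ in (b) belongs to $V_j$ because $v\in I_l\subseteq Z_{V_j}$. Since $V_j$ is nonprincipal, the intersection of these finitely many sets is infinite. Let $I_j$ consist of $m_j$ of its elements that have not been used before. By (b), the resulting sets form the required blow-up.
\end{proof}

By \eqref{hyp}, Lemma \ref{patterns} and Corollary \ref{fractional}, we may fix a proper coloring $c:X\to\nn$ of $G^*$. We also fix an enumeration $X=\{U_\xi:\xi<\omega_1\}$, with repetitions allowed, and put $X_\alpha=\{U_\xi:\xi<\alpha\}$.

\begin{notation}
Let $H=H(\omega_2)$. By CH, the tuple $z=(G,\ww,c,(U_\xi)_{\xi<\omega_1})$ belongs to $H$. Let $\mathcal{E}$ be the set of countable elementary submodels of $(H,\in)$ that contain $z$. The \emph{height} of $N\in\mathcal{E}$ is the ordinal $\alpha_N=N\cap\omega_1$.
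\end{notation}

Note that $X\cap N=X_{\alpha_N}$. If $N,M\in\mathcal{E}$ and $N\in M$, then $N\subseteq M$ and $\alpha_N<\alpha_M$.

\begin{defn}
Let $N\in\mathcal{E}$ and $u\in(\omega_1\setminus N)^r$. An ultrafilter $W\in\ww$ on $\alpha_N^r$ \emph{approximates $u$ over $N$} if $A\in W$ for every $A\in N$ with $u\in A\subseteq\omega_1^r$.
\end{defn}

In this situation $W^a$ contains every $B\in N$ with $u(a)\in B\subseteq\omega_1$. Taking $B=\omega_1\setminus\{\beta\}$ for $\beta<\alpha_N$, we see that $W^a$ is nonprincipal. Hence $W^a\in X$.

\begin{lem}\label{extension}
Let $W$ approximate $u\in(\omega_1\setminus N)^r$ over $N\in\mathcal{E}$, and let $v\in\omega_1\setminus N$. Then some $\widetilde W\in\ww$ approximates $u^\con v$ over $N$ and satisfies
\begin{enumerate}
\item[(i)] $\widetilde W^a=W^a$ for all $a<r$, and
\item[(ii)] $G(v)\notin U$ for every $U\in X_{\alpha_N}$ with $c(U)=c(\widetilde W^r)$.
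\end{enumerate}
\end{lem}
\begin{proof}
Put $\alpha=\alpha_N$ and
\[\mathcal{A}=\{A\cap\alpha^{r+1}:A\in N\text{ and }u^\con v\in A\subseteq\omega_1^{r+1}\}.\]
This family is countable and closed under finite intersections. Let $A$ be as in its definition and let $B\subseteq\alpha^r$ belong to $W$. The projection of $A$ to the first $r$ coordinates lies in $N$ and contains $u$, so it meets $B$ in some $y$. As $y\in N$, elementarity gives $\beta<\alpha$ with $y^\con\beta\in A$. Thus $A$ meets $B\times\alpha$. Lemma \ref{family} now provides $\widetilde W$ which approximates $u^\con v$ and satisfies (i).

For (ii), let $U\in X_\alpha=X\cap N$. Then $\alpha_U<\alpha$ and $Z_U\in N$. If $G(v)\in U$, then $v\in Z_U$, and so $Z_U\in\widetilde W^r$. Hence $U$ and $\widetilde W^r$ are adjacent in $G^*$ and have different colors.
\end{proof}

\section{Proof of Theorem \ref{main}}

We keep the objects fixed in the previous section. Our aim is to add a countable coloring of $G$ by a proper forcing that can be iterated without collapsing $\aleph_2$.

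\subsection{The partial order}
Following \cite{AM}, a finite set $\mm\subseteq\mathcal{E}$ is a \emph{symmetric system} if the following hold.
\begin{enumerate}
\item[(S1)] If $M,M'\in\mm$ have the same height, then there is a (unique) isomorphism $\Psi_{M,M'}:(M,\in)\to(M',\in)$, and it is the identity on $M\cap M'$.
\item[(S2)] If $N,M\in\mm$ and $\alpha_N<\alpha_M$, then $N\in M'$ for some $M'\in\mm$ of height $\alpha_M$.
\item[(S3)] If $N,M,M'\in\mm$, $N\in M$ and $\alpha_M=\alpha_{M'}$, then $\Psi_{M,M'}(N)\in\mm$.
\end{enumerate}
The maps $\Psi_{M,M'}$ fix $z$ and all countable ordinals in $M$, so they preserve heights. We use the amalgamation lemma for such systems from \cite[Section 2]{AM}. It states that if $\mm$ is a symmetric system, $M\in\mm$, and $\mathcal{N}\in M$ is a symmetric system with $\mm\cap M\subseteq\mathcal{N}$, then
\begin{equation}\label{amalgam}
\mm\cup\{\Psi_{M,M'}(N):N\in\mathcal{N},\ M'\in\mm,\ \alpha_{M'}=\alpha_M\}
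\end{equation}
is a symmetric system.

The \emph{level} of a vertex $v\in\omega_1$ in $\mm$ is the largest height $\alpha\mik v$ of a member of $\mm$. If there is no such height, then $v$ has no level.

\begin{defn}
Let $\pp$ consist of the pairs $p=(\mm_p,\gamma_p)$, where $\mm_p$ is a symmetric system and $\gamma_p$ is a finite partial map from $\omega_1$ to $[\nn]^{<\omega}\times\nn$, subject to the conditions below. The first coordinate of $\gamma_p(v)$ is denoted by $\Gamma_p(v)$, and levels refer to $\mm_p$.
\begin{enumerate}
\item[(P1)] If $v,w\in\dom\gamma_p$ are adjacent in $G$, then $\gamma_p(v)\neq\gamma_p(w)$.
\item[(P2)] For every $N\in\mm_p$ there are an enumeration $u$ of the vertices in $\dom\gamma_p$ of level $\alpha_N$ and an ultrafilter $W\in\ww$ approximating $u$ over $N$, such that $c(W^a)\in\Gamma_p(u(a))$ for all $a$.
\item[(P3)] If $v\in\dom\gamma_p$ has level $\alpha$, $U\in X_\alpha$ and $c(U)\in\Gamma_p(v)$, then $G(v)\notin U$.
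\end{enumerate}
We set $q\mik p$ if $\mm_q\supseteq\mm_p$ and $\gamma_q\supseteq\gamma_p$.
\end{defn}

Observe that $\pp\subseteq H$, so $|\pp|\mik2^{\aleph_1}$.

\begin{lem}\label{density}
For every $v\in\omega_1$ the set $\{p\in\pp:v\in\dom\gamma_p\}$ is dense. Hence $\pp$ forces that $G$ is countably chromatic.
\end{lem}
\begin{proof}
Let $v\notin\dom\gamma_p$, and let $k\in\nn$ differ from the second coordinates of all values of $\gamma_p$. If $v$ has no level, give it the color $(\emptyset,k)$. Suppose that it has level $\alpha$. For each $N\in\mm_p$ of height $\alpha$, apply Lemma \ref{extension} to $v$ and to the witnesses $u,W$ of (P2). Let $n_N$ be the value of $c$ at the last coordinate of the resulting ultrafilter. Give $v$ the color $(\Gamma,k)$, where $\Gamma$ is the set of all the numbers $n_N$. Then (P1) holds by the choice of $k$, (P2) by Lemma \ref{extension}(i), and (P3) by Lemma \ref{extension}(ii).

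By (P1), the union of the maps $\gamma_p$ over a generic filter is therefore a proper coloring of $G$ with countably many colors.
\end{proof}

\begin{lem}\label{compatible}
Let $q\in\pp$, $M\in\mm_q$ and $q'\in\pp\cap M$. Assume that
\begin{enumerate}
\item[(a)] $\mm_q\cap M\subseteq\mm_{q'}$ and $\gamma_q\upharpoonright\alpha_M\subseteq\gamma_{q'}$, and
\item[(b)] if $x\in\dom\gamma_{q'}$, $v\in\dom\gamma_q\setminus\alpha_M$ and $\gamma_{q'}(x)=\gamma_q(v)$, then $x\notin G(v)$.
\end{enumerate}
Then $q$ and $q'$ are compatible.
\end{lem}
\begin{proof}
Let $\mm$ be the system \eqref{amalgam} formed from $\mm_q$ and $\mathcal{N}=\mm_{q'}$, and let $\gamma=\gamma_q\cup\gamma_{q'}$. Since $\dom\gamma_{q'}\subseteq\alpha_M$, (a) shows that $\gamma$ is a function. By (b) it satisfies (P1).

The members of $\mm$ of height at least $\alpha_M$ belong to $\mm_q$. Every member of smaller height has the form $\Psi_{M,M'}(N)$ with $N\in\mm_{q'}$; for those that come from $\mm_q$, this follows from (S2), (S3) and (a). So the heights of $\mm$ below $\alpha_M$ are those of $\mm_{q'}$, and the remaining heights are those of $\mm_q$. Thus the vertices of $\dom\gamma$ below $\alpha_M$ have the same levels as in $q'$, and the others have the same levels as in $q$. This gives (P3). It also gives (P2) for the models of height at least $\alpha_M$ and for the members of $\mm_{q'}$.

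Finally, consider $\Psi_{M,M'}(N)$ with $N\in\mm_{q'}$. Condition (P2) for $N$ is a first order statement in $H$ about $N$, $z$ and the restriction of $\gamma$ to the level $\alpha_N$. All three belong to $M$, and $\Psi_{M,M'}$ fixes the last two. By elementarity of $M$ and $M'$, the same statement holds for $\Psi_{M,M'}(N)$. Hence $(\mm,\gamma)$ is a condition, and it extends $q$ and $q'$.
\end{proof}

\subsection{The selection by levels}\label{sub_selection}
Let $q\in\pp$ and $M\in\mm_q$. By (S2) we may choose
\[M=M_1\in M_2\in\cdots\in M_l\]
in $\mm_q$ whose heights are all the heights of $\mm_q$ that are at least $\alpha_M$. For $1\mik i\mik l$, let $u_i\in\omega_1^{r_i}$ and $W_i$ witness (P2) for $M_i$. The entries of $u_1,\ldots,u_l$ are exactly the elements of $\dom\gamma_q\setminus\alpha_M$. Put $t_{i,a}=\gamma_q(u_i(a))$ and $\Gamma_{i,a}=\Gamma_q(u_i(a))$.

The next lemma resembles the Fubini argument of \cite[Lemma 3]{TT}, with positive density replaced by membership in an ultrafilter of the right colors.

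\begin{lem}\label{selection}
In the above notation, let $T\in M$ be a subset of $\prod_{i=1}^l\omega_1^{r_i}$ that contains $(u_1,\ldots,u_l)$. Then there is $(x_1,\ldots,x_l)\in T\cap M$ such that
\begin{equation}\label{avoid}
x_i(a)\notin G(v)\quad\text{whenever $v\in\dom\gamma_q\setminus\alpha_M$ and $\gamma_q(v)=t_{i,a}$.}
\end{equation}
\end{lem}
\begin{proof}
Call $A\subseteq\omega_1^{r_i}$ \emph{$i$-large} if there is $W\in\ww$ of dimension $r_i$ such that $A\in W$ and, for all $a<r_i$, we have $W^a\in X$ and $c(W^a)\in\Gamma_{i,a}$. We define sets $T_i\subseteq\prod_{j=1}^i\omega_1^{r_j}$ by downward induction. Let $T_l=T$. Given $T_i$, write $T_i(\sigma)=\{x:\sigma^\con(x)\in T_i\}$ for its section at $\sigma$, and put
\[T_{i-1}=\Big\{\sigma\in\prod_{j=1}^{i-1}\omega_1^{r_j}:T_i(\sigma)\text{ is $i$-large}\Big\}.\]
These sets are definable in $H$ from $T$, $z$ and finitely many integers, so they belong to $M$.

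We first check by downward induction that $(u_1,\ldots,u_i)\in T_i$. For $i=l$ this is the hypothesis. Assume it for some $i\meg1$. The entries of $u_1,\ldots,u_{i-1}$ are smaller than $\alpha_{M_i}$, and $T_i\in M\subseteq M_i$. So the section $A=T_i(u_1,\ldots,u_{i-1})$ belongs to $M_i$. It contains $u_i$, and therefore $A\in W_i$. By (P2) the set $A$ is $i$-large, which means that $(u_1,\ldots,u_{i-1})\in T_{i-1}$. In particular, $T_0$ contains the empty sequence.

We now choose $x_1,\ldots,x_l$ in this order, so that $(x_1,\ldots,x_i)\in T_i\cap M$ and \eqref{avoid} holds for each $x_i$. Suppose that $(x_1,\ldots,x_{i-1})\in T_{i-1}\cap M$. The set $A=T_i(x_1,\ldots,x_{i-1})$ is $i$-large and belongs to $M$, so its largeness has a witness $W\in M$. Let $a<r_i$, and let $v\in\dom\gamma_q\setminus\alpha_M$ satisfy $\gamma_q(v)=t_{i,a}$. The level $\alpha$ of $v$ is at least $\alpha_M$. Hence
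\[W^a\in X\cap M\subseteq X_\alpha\quad\text{and}\quad c(W^a)\in\Gamma_{i,a}=\Gamma_q(v).\]
By (P3) we get $G(v)\notin W^a$. There are only finitely many such pairs $(a,v)$, so the set of $x\in A$ with $x(a)\notin G(v)$ for all of them belongs to $W$. Let $x_i$ be an element of this set that lies in the underlying set of $W$. That underlying set is a countable member of $M$, so $x_i\in M$, and the induction continues.
\end{proof}

Let $\Theta$ be a sufficiently large regular cardinal, and let $M^*$ be a countable elementary submodel of $H(\Theta)$ with $\pp\in M^*$. Since $\mathcal{E}$ is definable from $\pp$, the model $M^*$ contains, and hence includes, a member of $\mathcal{E}$. Thus $z\in M^*$ and $M^*\cap H\in\mathcal{E}$. Recall that a condition is \emph{$M^*$-generic} if, for every dense open $D\in M^*$, each of its extensions is compatible with a member of $D\cap M^*$.

\begin{lem}\label{generic}
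Let $M^*$ be as above and let $M=M^*\cap H$. Then every $p\in\pp$ with $M\in\mm_p$ is $M^*$-generic.
\end{lem}
\begin{proof}
Let $D\in M^*$ be dense open and let $q\mik p$. Extending $q$, we may assume that $q\in D$. We use the notation introduced before Lemma \ref{selection}. Let $T$ be the set of all $(x_1,\ldots,x_l)\in\prod_{i=1}^l\omega_1^{r_i}$ for which there is $q'\in D$ with $\mm_q\cap M\subseteq\mm_{q'}$ and
\[\gamma_{q'}=(\gamma_q\upharpoonright\alpha_M)\cup\{(x_i(a),t_{i,a}):1\mik i\mik l,\ a<r_i\}.\]
The parameters $D$, $\mm_q\cap M$, $\gamma_q\upharpoonright\alpha_M$ and $(t_{i,a})$ belong to $M^*$. So $T\in M^*\cap H=M$. The condition $q$ itself shows that $(u_1,\ldots,u_l)\in T$.

Take $(x_1,\ldots,x_l)\in T\cap M$ as in Lemma \ref{selection}. By elementarity it has a witness $q'\in D\cap M^*$, and then $q'\in M$. Hypothesis (a) of Lemma \ref{compatible} is part of the definition of $T$. Hypothesis (b) holds for the vertices $x_i(a)$ by \eqref{avoid}, and for the other vertices of $\dom\gamma_{q'}$ by (P1) for $q$. Therefore $q$ and $q'$ are compatible.
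\end{proof}

\begin{lem}\label{pic}
Let $M_0^*$ and $M_1^*$ be countable elementary submodels of $H(\Theta)$ containing $\pp$, and let $h:M_0^*\to M_1^*$ be an isomorphism which is the identity on $M_0^*\cap M_1^*$. Then for every $p\in\pp\cap M_0^*$ there is an $M_0^*$-generic condition $p^*\mik p,h(p)$ which forces, for each $s\in\pp\cap M_0^*$, that $s$ lies in the generic filter if and only if $h(s)$ does.
\end{lem}
\begin{proof}
Put $N_0=M_0^*\cap H$ and $N_1=M_1^*\cap H$. These models have the same height, and $h\upharpoonright N_0=\Psi_{N_0,N_1}$. So $(\{N_0,N_1\},\emptyset)$ is a condition. By Lemma \ref{compatible}, it has a common extension $p^*$ with $p$. By Lemma \ref{generic}, $p^*$ is $M_0^*$-generic.

Let $q\mik p^*$ and $s\in\pp\cap M_0^*$. We have $h(s)=(h[\mm_s],\gamma_s)$. By (S3) for $\mm_q$, it follows that $q\mik s$ if and only if $q\mik h(s)$. This gives the remaining assertions.
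\end{proof}

The case $M_0^*=M_1^*$ of Lemma \ref{pic} says that $\pp$ is proper. The lemma as a whole implies that $\pp$ satisfies Shelah's $\aleph_2$-properness isomorphism condition ($\aleph_2$-p.i.c.), which asks for the same conclusion for certain pairs of models only (see \cite[Chapter VIII, \S2]{Sh} or \cite{Ab}). We summarize what has been proved.

\begin{cor}\label{onestep}
Assume CH. Let $G$ be a graph on $\omega_1$ whose patterns have bounded fractional chromatic number. Then there is a proper partial order with the $\aleph_2$-p.i.c., of cardinality at most $2^{\aleph_1}$, which forces that $G$ is countably chromatic.
\end{cor}

\subsection{Completion of the proof}
We no longer assume CH. The patterns of a graph depend only on its finite subgraphs, so they do not change in forcing extensions.

\begin{proof}[Proof of Theorem \ref{main}]
Assertion (i) says that every graph on $\omega_1$ whose patterns have bounded fractional chromatic number is countably chromatic.

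Assume PFA and let $G$ be such a graph. Collapse $2^{\aleph_0}$ to $\aleph_1$ with countable conditions, so that CH holds, and then force as in Corollary \ref{onestep}. This two-step iteration is proper, and there is a name for a proper coloring of $G$ by natural numbers. For $v\in\omega_1$, the conditions that decide the color of $v$ form a dense set. A filter meeting these $\aleph_1$ sets gives a proper coloring of $G$ in the ground model.

For the relative consistency we use the following theorem of Shelah (see \cite[Chapter VIII, \S2]{Sh} or \cite{Ab}). If CH holds and $(\pp_\xi)_{\xi\mik\omega_2}$ is a countable support iteration of proper partial orders with the $\aleph_2$-p.i.c., then every $\pp_\xi$ is proper and has the $\aleph_2$-chain condition, and $\pp_\xi$ forces CH for $\xi<\omega_2$.

Start from a model of the Generalized Continuum Hypothesis. At each stage consider a graph on $\omega_1$. If its patterns have bounded fractional chromatic number, force as in Corollary \ref{onestep}; otherwise force trivially. Inductively, by the chain condition, each $\pp_\xi$ has a dense subset of size at most $\aleph_2$ and there are only $\aleph_2$ nice $\pp_\xi$-names for subsets of $\omega_1$. In particular, each iterand has size at most $\aleph_2$. By the usual bookkeeping, we can arrange that every graph on $\omega_1$ in an intermediate model is considered at some later stage. By the chain condition again, every graph on $\omega_1$ in the final model belongs to an intermediate one. Hence (i) holds in the final model.

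It remains to derive (ii) from (i). Let $0<\delta\mik1$ and let $F$ be a pattern of $G$ on $\{0,\ldots,k-1\}$ with $\chi_f(F)>1/\delta$. By (F2) there are positive integers $m_0,\ldots,m_{k-1}$, with sum $m$, such that $\sum_{i\in S}m_i<\delta m$ for every independent subset $S$ of $F$. Given $n\meg m$, let $t=\lfloor n/m\rfloor$ and take a blow-up $I_0,\ldots,I_{k-1}$ of $F$ in $G$ with $|I_i|=tm_i$. The indices of the blocks met by an independent set of $G$ form an independent set of $F$. So an independent subset of $\bigcup_iI_i$ has fewer than $\delta tm$ elements. Adding $n-tm$ arbitrary vertices, we obtain $i_G(n)\mik\delta n+m$. Since $\delta$ was arbitrary, (ii) follows.
\end{proof}

\section{Proof of Theorem \ref{example}}

The graph will be a subgraph of the comparability graph of a tree of transfinite sequences. Such graphs are a familiar source of examples with uncountable chromatic number (see \cite{So}, \cite{BP}). The estimate for independent sets is a variant of the usual one for the shift graph.

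Fix an infinite cardinal $\kappa$. Let $\mathcal{T}$ be the set of all sequences of elements of $\kappa^+$ of length less than $\kappa^+$, ordered by inclusion. Let $V$ be the set of sequences in $\mathcal{T}$ of successor length, and let $\ell(s)$ denote the last entry of $s\in V$. Then $|V|=(\kappa^+)^\kappa=2^\kappa$. We join $s\in V$ to a longer sequence $t\in V$ if
\[s^\con\ell(t)\subseteq t\quad\text{and}\quad\ell(s)\neq\ell(t).\]
Call the resulting graph $G_\kappa$. The map $\ell$ is a proper coloring of $G_\kappa$ with $\kappa^+$ colors. A triangle would be a chain $s\subsetneq t\subsetneq w$. Both $\ell(t)$ and $\ell(w)$ would then equal the entry of $w$ that follows $s$, so $t$ and $w$ could not be adjacent. Hence $G_\kappa$ is triangle-free, and Theorem \ref{example} follows from the next two lemmas.

\begin{lem}
The graph $G_\kappa$ is $1/4$-filling.
\end{lem}
\begin{proof}
Let $Y\subseteq V$ be finite and nonempty. For $s\in Y$ put
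\[D(s)=\{\lambda\neq\ell(s):s^\con\lambda\subseteq t\text{ for some }t\in Y\}.\]
To each pair $(s,\lambda)$ with $\lambda\in D(s)$ assign a minimal $t\in Y$ with $s^\con\lambda\subseteq t$. Then $s$ is the longest proper initial segment of $t$ in $Y$, so $t$ determines the pair. Consequently $\sum_{s\in Y}|D(s)|\mik|Y|$.

Let $R$ be a uniformly random subset of the finite set $\bigcup_{s\in Y}(D(s)\cup\{\ell(s)\})$, and put
\[I=\{s\in Y:\ell(s)\in R\text{ and }D(s)\cap R=\emptyset\}.\]
If $s\subsetneq t$ are adjacent members of $Y$, then $\ell(t)\in D(s)$. So $I$ is independent. By convexity, its expected size is
\[\sum_{s\in Y}2^{-1-|D(s)|}\meg\frac{|Y|}{2}\,2^{-\frac{1}{|Y|}\sum_{s\in Y}|D(s)|}\meg\frac{|Y|}{4}.\qedhere\]
\end{proof}

\begin{lem}
The graph $G_\kappa$ has no proper coloring with $\kappa$ colors.
\end{lem}
\begin{proof}
Suppose that $d:V\to\kappa$ is a proper coloring.

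\smallskip
\noindent\textbf{Claim.} For every $s\in\mathcal{T}$ and $\lambda<\kappa^+$ there is $t\in V$ with $s\subseteq t$ and $\ell(t)=\lambda$, such that $d(w)\neq d(t)$ for every $w\in V$ with $t\subseteq w$ and $\ell(w)\neq\lambda$.

\begin{proof}[Proof of Claim]
We define an increasing sequence $(s_i)_{i\mik\kappa}$ in $\mathcal{T}$, starting with $s_0=s$ and taking unions at limit stages. Given $s_i$, if there is $w_i\in V$ with $s_i\subseteq w_i$, $\ell(w_i)\neq\lambda$ and $d(w_i)=i$, put $s_{i+1}=w_i{}^\con\lambda$. Otherwise put $s_{i+1}=s_i$. All lengths stay below $\kappa^+$, since $\kappa^+$ is regular.

Let $t=s_\kappa{}^\con\lambda$ and $i=d(t)$. If $w_i$ had been chosen, it would be a neighbor of $t$ of the same color. So no $w\in V$ with $s_i\subseteq w$ and $\ell(w)\neq\lambda$ has color $i$, and $t$ is as required.
\end{proof}

By recursion on $\lambda<\kappa^+$, let $t_\lambda$ be given by the claim for $\lambda$ and $s=\bigcup_{\mu<\lambda}t_\mu$. If $\mu<\lambda$, then $t_\mu\subseteq t_\lambda$ and $\ell(t_\lambda)\neq\mu$, so $d(t_\lambda)\neq d(t_\mu)$. Thus $d$ takes $\kappa^+$ different values, a contradiction.
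\end{proof}

Under CH the graph $G_{\aleph_0}$ has $\aleph_1$ vertices. Together with Theorem \ref{main}(ii), this proves Corollary \ref{independence}.

\section{Some further consequences}

By Corollary \ref{fractional}, the finite subgraphs of $G_{\aleph_0}$ have unbounded fractional chromatic number, although the graph is $1/4$-filling. Finite graphs exhibiting such a gap were constructed in \cite{DOW}. This gap is the reason why Corollary \ref{fractional} has to be applied to $G^*$ rather than to $G$.

Since PFA implies $2^{\aleph_0}=\aleph_2$ (see \cite[Chapter 31]{J}), our two theorems determine the smallest examples under that axiom.

\begin{cor}
Assume PFA and let $0<\delta\mik1/4$. The least number of vertices of an uncountably chromatic $\delta$-filling graph is $\aleph_2$.
\end{cor}

Erd\H{o}s, Hajnal and Szemer\'edi \cite{EHS} also constructed uncountably chromatic graphs in which every subgraph on $n$ vertices becomes bipartite after the removal of $O(n^{3/2})$ edges. Under PFA no such graph has $\aleph_1$ vertices.

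\begin{cor}
Assume PFA, and let $G$ be an uncountably chromatic graph with $\aleph_1$ vertices. Then there is $\eta>0$ such that, for all large $n$, some subgraph of $G$ on $n$ vertices cannot be made bipartite by removing fewer than $\eta n^2$ edges.
\end{cor}
\begin{proof}
By Theorem \ref{main}(i) with $\delta=1/2$, some pattern of $G$ is not bipartite. So a cycle of some odd length $k$ is a pattern of $G$. Its blow-up with blocks of size $m=\lfloor n/k\rfloor$ contains $m^k$ cycles that visit the blocks in order, and each edge lies on $m^{k-2}$ of them. At least $m^2$ edges must therefore be removed.
\end{proof}

We leave two questions open. The first is whether Martin's Axiom together with the negation of CH implies the statement in Theorem \ref{main}. The second is whether the constant $1/4$ in Theorem \ref{example} can be replaced by every $\delta<1/2$.

\end{document}
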